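\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage{xspace}
\usepackage{natbib}
\bibpunct{[}{]}{,}{a}{,}{,}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setlist[itemize]{leftmargin=2em,itemsep=2pt,topsep=4pt}
\setlist[enumerate]{leftmargin=2.6em,itemsep=2pt,topsep=4pt}

\theoremstyle{plain}
\newtheorem{maintheorem}{Main Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CLS}{\ensuremath{\mathsf{CLS}}\xspace}
\newcommand{\PPAD}{\ensuremath{\mathsf{PPAD}}\xspace}
\newcommand{\PLS}{\ensuremath{\mathsf{PLS}}\xspace}
\newcommand{\UEOPL}{\ensuremath{\mathsf{UEOPL}}\xspace}
\newcommand{\PUEOPL}{\ensuremath{\mathsf{PromiseUEOPL}}\xspace}
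\newcommand{\LPT}{\textnormal{\textsc{LP-Type-Basis}}\xspace}
\newcommand{\Line}{\textnormal{\textsc{Unique-Line}}\xspace}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\defeq}{\coloneqq}
\DeclareMathOperator{\Tr}{Tr}

\title{The Complexity of LP-Type Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that solving an LP-type problem of combinatorial dimension $d$ takes $2^{\Omega(d^{1/3})}$ queries, even for randomized and quantum algorithms. Every randomized pivot rule needs $2^{\Omega(\sqrt{d/\log d})}$ pivots, so the subexponential bound of Kalai and of Matou\v{s}ek, Sharir, and Welzl is optimal for pivot rules up to a logarithmic factor in the exponent. When the objective is given by a circuit, the problem is $\PUEOPL$-hard.
\end{abstract}

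\section{Introduction}
\label{sec:intro}

\citet{DP11} defined the class $\CLS$ to hold a list of problems from optimization and game theory for which neither efficient algorithms nor hardness results were known. One part of that list is now understood. Gradient descent is complete for $\CLS=\PPAD\cap\PLS$ \citep{FGHS22}. So is finding a mixed Nash equilibrium in congestion games \citep{BR21} and, by the recent work of \citet{APY26}, in network congestion and network coordination games. The other part consists of problems with a unique solution, such as simple stochastic games and the P-matrix linear complementarity problem (P-LCP). These lie in the subclass $\UEOPL$ \citep{FGMS20}, and \citet{APY26} ask whether their two-way decoding technique can shed light on problems of this kind.

For three decades, the main general framework for solving such problems has been that of \emph{LP-type problems} \citep{SW92}. It keeps two properties of linear programming. Adding constraints never improves the optimum, and optimality can be checked one constraint at a time. The relevant parameter is the \emph{combinatorial dimension} $d$, the largest number of constraints needed to determine an optimum. \citet{Kalai92} and \citet{MSW96} discovered randomized pivot rules for linear programming that take $2^{O(\sqrt{d\log d})}$ steps when there are polynomially many constraints, and the latter analysis uses only the abstract framework. The same method gave the first subexponential algorithms for simple stochastic games \citep{Ludwig95,Halman07}.

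Several problems in $\UEOPL$ have recently been solved in polynomial time. They include $\ell_\infty$-contraction, and hence simple stochastic games (see the account of OpenAI's algorithm by \citealp{Fearnley26}), as well as \textsc{Arrival} \citep{FK26}. It is natural to ask whether a single combinatorial algorithm could do the same for all LP-type problems. Superpolynomial lower bounds are known for particular pivot rules, starting with \citet{Matousek94}. Against \emph{all} algorithms, the strongest published bound we know of is nearly quadratic, and it holds only for deterministic algorithms \citep{SS04}.

\subsection{Our results}
\label{sec:results}

An LP-type problem assigns a value $w(G)$ to every subset $G$ of a set $H$ of constraints. A \emph{basis} of $G$ is a minimal subset with the same value (see Section~\ref{sec:lptype}). We study the following problem.

\medskip
\noindent\LPT
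\begin{itemize}
\item \emph{Input:} A set $H$ of $n$ constraints, an integer $d$, and access to $w(G)$ for all $G\subseteq H$ with $|G|\le d+1$. It is promised that $(H,w)$ is an LP-type problem of dimension at most $d$.
\item \emph{Output:} A basis of $H$.
\end{itemize}

The two usual primitives, violation tests and basis computations, each cost $O(d)$ evaluations of $w$. Our lower bounds therefore apply to them as well.

\begin{maintheorem}
\label{thm:query}
Every randomized or quantum algorithm that solves \LPT with constant probability makes $2^{\Omega(d^{1/3})}$ queries. This holds even if $n\le 2d$, the basis of $H$ is unique, and the algorithm may query any set of at most $3n/4$ constraints.
\end{maintheorem}

Thus, with polynomially many constraints, the randomized query complexity of LP-type problems is $2^{d^{\Theta(1)}}$. For pivot rules we determine the exponent. A pivot rule repeatedly exchanges a constraint of its current basis for a violated one. It may use randomness, its entire history, and unbounded computation (Definition~\ref{def:pivot}).

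\begin{maintheorem}
\label{thm:pivot}
For every randomized pivot rule and every $d$, there is an LP-type problem with dimension at most $d$ and at most $2d$ constraints on which the rule makes $2^{\Omega(\sqrt{d/\log d})}$ pivots in expectation.
\end{maintheorem}

This matches the $2^{O(\sqrt{d\log d})}$ pivots of \citet{MSW96} up to a factor $O(\log d)$ in the exponent. Our third result shows that access to the code of $w$ is unlikely to help.

\begin{maintheorem}
\label{thm:ueopl}
When $w$ is given by a Boolean circuit, \LPT is $\PUEOPL$-hard, even if the basis of $H$ is unique.
\end{maintheorem}

In particular, the promise versions of the problems in $\UEOPL$, including P-LCP, reduce in polynomial time to LP-type problems. Under the obfuscation assumptions of \citet{BPR15}, there is no polynomial time algorithm for \LPT.

These results also have a reading in terms of potential games. Consider symmetric identical-interest games in which, for every menu of allowed actions, every pure Nash equilibrium maximizes the common payoff. By Lemma~\ref{lem:game}, finding a pure equilibrium of such a game is $\PUEOPL$-hard, and it takes $2^{\Omega(d^{1/3})}$ payoff queries with $d+1$ players.

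We do not settle the complexity of P-LCP or of unique sink orientations of cubes. In our instances a set of constraints may have many bases. The LP-type axioms allow this, but unique sink orientations do not.

\subsection{Technical overview}
\label{sec:overview}

The obstacle to a lower bound is that one cannot simply hide a long path in an LP-type problem. Every nonoptimal basis must be violated by some constraint of the optimal basis. Hence every answer has to point toward the solution without revealing it.

\paragraph{Basic idea.}
We split the constraints into two blocks and fix an exponentially long list of monotone tests, which alternate between the blocks. The value of $G$ is the position of the first test that it fails. Ties are broken by the number of constraints that $G$ has in the block being tested. This is an LP-type problem for \emph{any} list of tests, and its violated constraints are simply the missing constraints of that block. Each test accepts all sufficiently large subsets of its block, but a query cannot be large in both blocks. In its smaller block it must contain a \emph{key}, which is a small accepted set. An algorithm can find keys for the current test by filling one block at a time. We want to force it to do so for every test.

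\paragraph{Keeping the dimension small.}
A set that passes many tests must contain a small subset that passes the same tests. We arrange the tests as the post-order of a binary tree with $k$ levels, and let the keys of a node also pass the tests of its descendants. Every prefix of the list is a union of at most $k$ subtrees, so $k$ keys always suffice.

\paragraph{Hiding the keys of ancestors.}
The very first test now accepts the key of the root, and we must prevent an algorithm from extracting it. We give each level a size threshold that increases toward the root. A node receives so many random keys that every set above its threshold contains one. It receives so few that a fixed set below the previous threshold almost never does. For a large set, the keys of ancestors do not affect the outcome of a test. A smaller set contains one of them only with exponentially small probability. As a result, each query advances by at most one node.

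\paragraph{From random keys to circuits.}
For Main Theorem~\ref{thm:ueopl}, the keys of node $t$ encode the vertex at potential $t$ on a line, and the circuit for $w$ does not know this vertex. We change the construction so that, whenever the vertex is needed, \emph{either} it follows from the previous one by a successor step \emph{or} it can be list-decoded from the input set. This two-way decoding is in the spirit of \citet{FGHS22} and \citet{APY26}. They use it to decode solutions, whereas we use it to evaluate the instance.

\subsection{Further related work}
\label{sec:related}

\citet{Gartner95} extended the subexponential bound to \emph{abstract optimization problems} and proved an exponential lower bound for deterministic algorithms in that model. The oracle there returns an arbitrary improving set, and no locality is required. Lower bounds for individual randomized rules were proved by \citet{Matousek94} and \citet{MS06} in abstract settings, and by \citet{FHZ11} for linear programs. Unique sink orientations \citep{SzW01} and P-LCP fit into the slightly larger framework of violator spaces \citep{GMRS08}, to which our bounds also apply. The bound of \citet{SS04} is for acyclic unique sink orientations; see \citet{HZ26} for recent algorithms. \citet{MSk07} showed that removing degeneracy from an LP-type problem may require increasing its dimension.

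Elsewhere in $\CLS$, \citet{CGLRY26} proved a quasi-polynomial query lower bound for Tarski fixed points, and \citet{BFHS26} gave a subexponential time reduction from $\UEOPL$ to that problem. \citet{GGH26} characterized the complexity of bimatrix games with a unique equilibrium.

We borrow three standard tools. Storing one checkpoint per level of a binary tree goes back to the pebbling of \citet{Bennett89}, which \citet{BPR15} and \citet{HY20} used for total search problems. We reveal one node per query in the hybrid argument of \citet{BBBV97}, as \citet{GKNS21} do for convex optimization. Our decodable keys are a Reed--Solomon code concatenated with a Hadamard code, as in \citet{STV01}.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Notation.}
We write $[s]\defeq\{1,\dots,s\}$, $G+h\defeq G\cup\{h\}$, and $G-e\defeq G\setminus\{e\}$. Tuples are ordered lexicographically, and the symbol $\top$ is larger than every tuple.

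\subsection{LP-type problems}
\label{sec:lptype}

Let $H$ be a finite set and let $w$ map the subsets of $H$ to a totally ordered set. The \emph{violators} of $G\subseteq H$ are $V(G)\defeq\{h\in H: w(G+h)>w(G)\}$.

\begin{definition}[\citealp{SW92}]
The pair $(H,w)$ is an \emph{LP-type problem} if, for all $F\subseteq G\subseteq H$,
\[
w(F)\le w(G)\quad\text{(monotonicity)},\qquad
w(F)=w(G)\ \Longrightarrow\ V(F)=V(G)\quad\text{(locality)}.
\]
A \emph{basis} of $G$ is an inclusion-minimal $B\subseteq G$ with $w(B)=w(G)$. The \emph{dimension} is the largest size of a basis of any set.
\end{definition}

The dimension is at most $d$ if and only if every set has a subset of size at most $d$ with the same value. A basis of $G$ can be found with $|G|+1$ evaluations, by trying to delete each element in turn.

\begin{lemma}
\label{lem:game}
Let $(H,w)$ be an LP-type problem of dimension at most $d$, and let $\emptyset\ne G\subseteq H$. Suppose that each of $d+1$ players chooses an element of $G$, and that all receive the value of the set of chosen elements. Then every pure Nash equilibrium has payoff $w(G)$.
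\end{lemma}
\begin{proof}
Let $B$ be a basis of the chosen set, and suppose that $w(B)<w(G)$. Some $h\in G$ violates $B$. Otherwise, by locality, we could add the elements of $G$ to $B$ one at a time without changing the value. Since $|B|\le d$, there is a player without whom all of $B$ is still chosen. This player gains by switching to $h$.
\end{proof}

\begin{definition}
\label{def:pivot}
Let $(H,w)$ have dimension at most $d$. A \emph{pivot rule} maintains a set $B$ of exactly $d$ constraints, starting from a given one. It sees $w(B)$ and $V(B)$, and it stops if $V(B)=\emptyset$. Otherwise it chooses $h\in V(B)$ and sees the values of $G\defeq B+h$ and of all sets $G-e$. It then replaces $B$ by a set $G-e$ with $w(G-e)=w(G)$. Its choices may depend arbitrarily on its history and on random coins.
\end{definition}

Giving the value $-\infty$ to all sets with fewer than $d$ elements makes the problem basis-regular in the sense of \citet{MSW96}. Their algorithm is then a pivot rule in the above sense.

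\subsection{Unique end of potential line}
\label{sec:ueopl-def}

The class $\PUEOPL$ consists of the promise problems that reduce in polynomial time to the violation-free version of unique end of potential line \citep{FGMS20}. We call that version \Line.

\medskip
\noindent\Line
\begin{itemize}
\item \emph{Input:} Circuits $S,P:\{0,1\}^L\to\{0,1\}^L$ and $\Phi:\{0,1\}^L\to\{0,\dots,2^k-1\}$. It is promised that the strings $x$ with $S(x)\ne x$ or $P(x)\ne x$ form a single line $0^L=x_0,x_1,\dots,x_r$. Here $S(x_j)=x_{j+1}$ and $P(x_{j+1})=x_j$ for $j<r$, while $P(S(x_r))\neq x_r$. Moreover, $0=\Phi(x_0)<\dots<\Phi(x_r)$.
\item \emph{Output:} The end $x_r$ of the line.
\end{itemize}

\section{A tree of locks}
\label{sec:construction}

Fix positive integers $k$ and $m$, and set
\[
s\defeq 4km,\qquad r_i\defeq(3k+i)m\quad\text{for }0\le i\le k.
\]
Thus $r_0=3s/4$ and $r_k=s$.

\begin{definition}
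\label{def:lock}
A \emph{lock of level $\ell\in[k]$} is a family $\cK$ of subsets of $[s]$ that is closed under taking supersets and has the following properties. Its minimal members are called \emph{keys}.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} Every key has at most $m$ elements.
\item\label{L2} Every set of at least $r_\ell$ elements belongs to $\cK$.
\item\label{L3} If $\ell=k$, there is exactly one key.
\end{enumerate}
\end{definition}

Consider the complete binary tree with leaves at level $1$ and root at level $k$. We number its nodes $1,\dots,N\defeq2^k-1$ in post-order, and write $\ell(t)$ for the level of node $t$. Every subtree is an interval that ends at its root. We write $\alpha\succeq t$ if $\alpha$ is $t$ or an ancestor of $t$; this implies $\alpha\ge t$.

Every prefix $\{1,\dots,t\}$ is a union of at most $k$ subtrees. This follows by induction on $k$, since a prefix is the whole tree, a prefix of the left subtree, or the left subtree together with a prefix of the right one.

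\subsection{The two-block construction}

Give each node $t$ a lock $\cK_t$ of level $\ell(t)$, and define
\[
\cL_t\defeq\bigcup_{\alpha\succeq t}\cK_\alpha .
\]
Each $\cL_t$ is closed under supersets, its minimal members have at most $m$ elements, and $\cL_\alpha\subseteq\cL_t$ whenever $\alpha\succeq t$.

The set $H$ consists of two \emph{blocks}, each a copy of $[s]$, so $n=8km$. For $G\subseteq H$, we write $G_1,G_2\subseteq[s]$ for its two parts. We say that $G$ \emph{passes test $(t,a)\in[N]\times\{1,2\}$} if $G_a\in\cL_t$, and we define
\begin{equation}
\label{eq:w}
w(G)\defeq
\begin{cases}
(t,a,|G_a|)&\text{if $(t,a)$ is the first test that $G$ fails},\\
\top&\text{if $G$ passes all tests}.
\end{cases}
\end{equation}
In the first case, $G$ is \emph{at node $t$}, block $a$ is \emph{active}, and the other block is \emph{inactive}.

In the proofs we also \emph{erase} nodes. To erase $\alpha$ is to replace $\cK_\alpha$ by the empty family in the definitions above.

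\begin{lemma}
\label{lem:lptype}
The pair $(H,w)$ is an LP-type problem of dimension at most $5km$. If $w(F)\ne\top$, then $V(F)$ consists of the elements of the active block that are not in $F$. Both statements remain true after erasing any nodes. If no node is erased, then $w(H)=\top$, and the unique basis of $H$ consists of the key of the root in each block.
\end{lemma}
\begin{proof}
Let $F\subseteq G$. Then $G$ passes every test that $F$ passes. If $w(F)=\top$, then $w(G)=\top$ and neither set has violators. Otherwise, let $(t,a)$ be the first test that $F$ fails. If $F_a=G_a$, then $G$ also fails it, and $w(G)=w(F)$. If $F_a\ne G_a$, then $|G_a|>|F_a|$, so $w(G)>w(F)$ whether or not $G$ passes $(t,a)$. This proves monotonicity and the description of $V(F)$. It also proves locality, because $w(F)=w(G)$ forces the same active block $a$ and $F_a=G_a$.

For the dimension, suppose first that $G$ has active block $a$ and inactive block $b$. The tests on block $b$ that precede the first failed test belong to a prefix of the nodes. Cover this prefix by at most $k$ subtrees contained in it. For the root $\alpha$ of each subtree, choose a minimal member of $\cL_\alpha$ inside $G_b$. Let $F_b$ be the union of these sets, and let $F_a\defeq G_a$. Then $F$ first fails at the same test as $G$, so $w(F)=w(G)$. Moreover, $|F|\le s+km=5km$.

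Finally, $\cL_N=\cK_N\subseteq\cL_t$ for all $t$. Hence $w(G)=\top$ if and only if both $G_1$ and $G_2$ belong to $\cK_N$. The remaining claims follow from \ref{L1} and \ref{L3}.
\end{proof}

\subsection{What a query reveals}

We call $G\subseteq H$ \emph{small} if $|G|\le3n/4$. A small set has a block $a$ with $|G_a|\le r_0$. We say that $G$ \emph{picks} node $\alpha$ if
\[
G_a\in\cK_\alpha\quad\text{and}\quad|G_a|\le r_{\ell(\alpha)-1}\qquad\text{for some block }a.
\]
Let $w^t$ be the function \eqref{eq:w} after erasing all nodes larger than $t$. It depends only on $\cK_1,\dots,\cK_t$.

\begin{lemma}
\label{lem:reveal}
If $G$ is small and picks no node $\alpha\ge t$, then $w(G)=w^t(G)$.
\end{lemma}
\begin{proof}
Let $b$ be a block with $|G_b|\le r_0$. Then $G_b\notin\cK_\alpha$ for all $\alpha\ge t$, so $G$ fails test $(t,b)$. It remains to show that erasing does not change the outcome of any test $(t',a)$ with $t'\le t$. Suppose that $G_a\in\cK_\alpha$ for an erased node $\alpha\succeq t'$. Then $\alpha$ is a proper ancestor of $t'$. Since $G$ does not pick $\alpha$, we have $|G_a|>r_{\ell(\alpha)-1}\ge r_{\ell(t')}$. By \ref{L2}, $G_a\in\cK_{t'}$, so the test is still passed after erasing.
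\end{proof}

\subsection{Random locks}

\begin{lemma}
\label{lem:random}
For every $\ell\in[k]$, there is a distribution on locks $\cK$ of level $\ell$ such that, for all $0\le i<\ell$ and all $X\subseteq[s]$ with $|X|\le r_i$,
\[
\Pr[X\in\cK]\le 6s\,e^{-(\ell-i)m/(4k)} .
\]
\end{lemma}
\begin{proof}
Draw $M$ independent uniform tuples from $[s]^m$. Let $\cK$ consist of the sets that contain all entries of at least one tuple. This family is closed under supersets and satisfies \ref{L1}.

For $\ell=k$, take $M=1$. Then \ref{L2} and \ref{L3} hold, and $\Pr[X\in\cK]\le(r_i/r_k)^m$.

For $\ell<k$, take $M\defeq\lceil2s(s/r_\ell)^m\rceil\le3s(s/r_\ell)^m$. A fixed set of at least $r_\ell$ elements lies outside $\cK$ with probability at most $(1-(r_\ell/s)^m)^M\le e^{-2s}$. So \ref{L2} fails with probability at most $2^se^{-2s}\le1/2$, and we condition on it holding. After conditioning,
\[
\Pr[X\in\cK]\le2M(r_i/s)^m\le6s(r_i/r_\ell)^m .
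\]
In both cases the claim follows from $r_i/r_\ell\le1-(\ell-i)/(4k)$.
\end{proof}

\section{The lower bounds}
\label{sec:lower}

In this section, the locks $\cK_1,\dots,\cK_N$ are drawn independently according to Lemma~\ref{lem:random}.

\subsection{Arbitrary algorithms}

We prove the following quantitative form of Main Theorem~\ref{thm:query}.

\begin{theorem}
\label{thm:query-full}
Let $m=16k^2$, so that $n=128k^3$ and the dimension is at most $80k^3$. A randomized or quantum algorithm that makes at most $2^k-2$ queries to $w$ on small sets outputs the basis of $H$ with probability at most $5\sqrt n\,2^{-k}$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:random} and a union bound over nodes and blocks, a fixed set picks some node with probability at most
\[
p\defeq2^k\cdot2\cdot6s\,e^{-4k}=6n\,(2/e^4)^k .
\]

It suffices to consider a quantum algorithm that makes $T\le N-1$ queries. Encode the values as bit strings of a fixed length. The oracle $O$ maps $|G,z\rangle$ to $|G,z\oplus w(G)\rangle$ for small $G$, and it acts as the identity for all other $G$. Let $O_t$ be the corresponding oracle for $w^t$.

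In the \emph{truncated run}, the $t$-th query is answered by $O_t$. Let $\psi_t$ be the state just before this query, and let $\psi$ be the final state. Let $\varphi$ be the final state of the real run. Replacing the oracles one at a time, starting with the first, gives
\[
\|\varphi-\psi\|\le\sum_{t=1}^T\|(O-O_t)\psi_t\| .
\]

Let $\Pi_t$ project onto the queries that pick a node $\alpha\ge t$. Lemma~\ref{lem:reveal} gives $\|(O-O_t)\psi_t\|\le2\|\Pi_t\psi_t\|$. The state $\psi_t$ depends only on $\cK_1,\dots,\cK_{t-1}$, whereas $\Pi_t$ depends only on $\cK_t,\dots,\cK_N$. Therefore $\E\|\Pi_t\psi_t\|^2\le p$, and Jensen's inequality yields $\E\|\varphi-\psi\|\le2T\sqrt p$.

Now let $\Pi$ project onto the outputs that pick the root. The basis of $H$ is such an output, since $m\le r_{k-1}$. As $T<N$, the state $\psi$ is independent of $\cK_N$, so $\E\|\Pi\psi\|^2\le p$. The success probability is at most
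\[
\E\|\Pi\varphi\|^2\le\E\|\Pi\varphi\|\le(2T+1)\sqrt p
\le2\sqrt{6n}\,\bigl(2\sqrt2/e^2\bigr)^k\le5\sqrt n\,2^{-k}.\qedhere
\]
\end{proof}

Given a large $d$, take the largest $k$ with $80k^3\le d$. Then $n\le2d$ and $d+1\le96k^3=3n/4$, so Main Theorem~\ref{thm:query} follows.

\subsection{Pivot rules}

A general algorithm can probe the test of a high node exponentially often. A pivot rule stays at each test for at most $s$ steps. For pivot rules it is therefore enough that each node is hidden from its children except with inverse polynomial probability, which allows much shorter keys.

\begin{theorem}
\label{thm:pivot-full}
Let $k$ be sufficiently large, let $m=4k\lceil10\ln k\rceil$, and let $5km\le d<6km$. Fix a pivot rule and a starting set of size $d$. For every node $t$, with probability at least $1/2$ the rule holds a set at node $t$ at some time.
\end{theorem}
\begin{proof}
We may fix the coins of the rule. Let $w'$ be the function \eqref{eq:w} after erasing all nodes $\alpha\succeq t$. No node smaller than $t$ is erased, and under $w'$ every set is at a node $\le t$.

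Run the rule on $w'$. Let $B^0=G^0$ be the starting set. For $j\ge1$, let $G^j$ be $B^{j-1}$ together with the entering constraint, and let $B^j\subseteq G^j$ be the next set. We stop at the first index $J$ for which $G^J$ is at node $t$. This index exists, because the value increases at every step and every set at a node smaller than $t$ has a violator. The sets $G^0,\dots,G^J$ are small, and they are independent of the locks $\cK_\alpha$ with $\alpha\succeq t$.

For $\alpha\succeq t$, let $\mathcal J_\alpha$ be the set of indices $j\le J$ such that, under $w'$, the set $G^j$ is at a node in the subtree of $\alpha$. This is an interval ending at $J$. Call $\alpha$ \emph{bad} if $G^j$ picks $\alpha$ for some $j\in\mathcal J_\alpha$.

\paragraph{If no node is bad, the real run visits $t$.}
Let $j<J$, and let $F$ be $G^j$ or a set $G^j-e$. We claim that $w(F)=w'(F)$. Let $(t',a)$ be the first test that $F$ fails under $w'$. Then $t'<t$, so $|F_a|<r_{\ell(t')}$ by \ref{L2}. Restoring the erased locks only makes tests easier. Hence $w(F)\ne w'(F)$ would require $F_a\in\cK_\alpha$ for some $\alpha\succeq t$ that is a proper ancestor of $t'$. In that case
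\[
G^j_a\in\cK_\alpha\qquad\text{and}\qquad|G^j_a|\le|F_a|+1\le r_{\ell(t')}\le r_{\ell(\alpha)-1}.
\]
Moreover, $G^j$ is at a node between $t'$ and $t$, so $j\in\mathcal J_\alpha$. Then $\alpha$ would be bad, which proves the claim.

The violators of a set are determined by the set and its value. So the real run produces the same sets $G^0,\dots,G^J$. The set $G^J$ passes all tests at nodes smaller than $t$. It is small and picks no $\alpha\succeq t$, so it fails a test at $t$. The set that the rule holds next has the same value as $G^J$, and is therefore at node $t$.

\paragraph{Large blocks are rare.}
The rest of the proof concerns the run on $w'$. By Lemma~\ref{lem:lptype}, the entering constraint lies in the active block of the old set, and the leaving constraint lies in the inactive block of the new set. Hence a block does not grow in a pivot after which it is inactive. It shrinks if it is inactive both before and after the pivot.

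Suppose that $s\le j<J$ and $|G^j_a|>r_{i-1}$ for some $i\ge1$. Then $|B^j_a|\ge r_{i-1}>0$. Block $a$ cannot have shrunk $s$ times in a row, so it is active in one of $B^{j-s},\dots,B^j$. In the last such set it has at least $r_{i-1}$ elements and fails its test. By \ref{L2}, that set is at a node of level at least $i$.

Fix $\alpha\succeq t$, write $\ell\defeq\ell(\alpha)$, and let $1\le i<\ell$. The subtree of $\alpha$ has fewer than $2^{\ell-i+1}$ nodes of level at least $i$. The run holds at most $2s$ sets at each node. By the previous paragraph, the number of $j\in\mathcal J_\alpha$ for which $G^j$ has a block with more than $r_{i-1}$ elements is at most
\begin{equation}
\label{eq:count}
(s+1)\cdot2s\cdot2^{\ell-i+1}+(s+1)\le10s^2\,2^{\ell-i}.
\end{equation}
The second term accounts for the first $s$ indices of $\mathcal J_\alpha$ and for $J$. We also have $|\mathcal J_\alpha|\le2s\cdot2^\ell$.

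\paragraph{Bad nodes are unlikely.}
For each part $G^j_a$ with $j\in\mathcal J_\alpha$ and $|G^j_a|\le r_{\ell-1}$, consider the least $i\ge0$ with $|G^j_a|\le r_i$. By \eqref{eq:count} and the bound on $|\mathcal J_\alpha|$, each $i\in\{0,\dots,\ell-1\}$ arises for at most $20s^22^{\ell-i}$ pairs $(j,a)$. These parts are independent of $\cK_\alpha$, and $e^{-m/(4k)}\le k^{-10}$. Lemma~\ref{lem:random} therefore gives
\[
\Pr[\alpha\text{ is bad}]\le\sum_{i=0}^{\ell-1}20s^2\,2^{\ell-i}\cdot6s\,k^{-10(\ell-i)}\le480s^3k^{-10}.
\]
There are at most $k$ nodes $\alpha\succeq t$, and $s=O(k^2\log k)$. Hence the probability that one of them is bad tends to $0$ as $k$ grows.
\end{proof}

Summing over $t$, the expected number of pivots is at least $N/2-1$, and some choice of locks attains this bound. Given a large $d$, take the largest $k$ with $5km\le d$. Then $d<6km$, $n\le2d$, and $k=\Omega(\sqrt{d/\log d})$. This proves Main Theorem~\ref{thm:pivot}.

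\section{The reduction from \Line}
\label{sec:reduction}

We now prove Main Theorem~\ref{thm:ueopl}. The lock of each node will encode a vertex of the line. The function \eqref{eq:w} is not suitable for this purpose. If one block holds a key of a late node, the value may still depend on the lock of a much earlier node, whose vertex we cannot recover efficiently. We therefore let a set skip a subtree only when it holds keys in \emph{all} blocks. This change requires more blocks.

\subsection{The many-block construction}

We keep the tree and the locks $\cK_t$ of Section~\ref{sec:construction}, but we no longer use the families $\cL_t$. The set $H$ now consists of $K\defeq8k$ copies of $[s]$, so $n=Ks$. A set $G$ \emph{opens} node $t$ if $G_a\in\cK_t$ for every $a\in[K]$.

For each node $t$ we define two values $u_t(G),w_t(G)$ and two sets of blocks $I_t(G),A_t(G)\subseteq[K]$. If $t$ is a leaf, let $u_t(G)\defeq0$ and $I_t(G)\defeq\emptyset$. If $t$ has left child $\lambda$ and right child $\rho$, let
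\[
\bigl(u_t(G),\,I_t(G)\bigr)\defeq
\begin{cases}
\bigl((0,w_\lambda(G)),\ A_\lambda(G)\bigr)&\text{if $G$ does not open $\lambda$},\\
\bigl((1,w_\rho(G)),\ A_\rho(G)\bigr)&\text{if $G$ opens $\lambda$}.
\end{cases}
\]
Exactly one of the following three cases then applies.
\begin{itemize}
\item \emph{Open:} $G$ opens $t$. Set $w_t(G)\defeq\top$ and $A_t(G)\defeq\emptyset$.
\item \emph{Hidden:} $G_a\notin\cK_t$ for some $a\in I_t(G)$. Set $w_t(G)\defeq(u_t(G),0,0)$ and $A_t(G)\defeq I_t(G)$.
\item \emph{Exposed:} Otherwise, let $a$ be the least block with $G_a\notin\cK_t$. Set $w_t(G)\defeq(u_t(G),a,|G_a|)$ and $A_t(G)\defeq I_t(G)\cup\{a\}$.
\end{itemize}
The objective is $w_N$. Its values are nested tuples with $O(k)$ entries, so they can be written as $O(k\log n)$-bit integers in an order-preserving way.

Two facts follow directly from the definitions.
\begin{enumerate}[label=(F\arabic*)]
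\item\label{F1} $I_t(G)=\emptyset$ if and only if $t$ is a leaf or $G$ opens both children of $t$. This is because $A_{t'}(G)=\emptyset$ holds only in the open case.
\item\label{F2} If $a\in I_t(G)$, then $|G_a|<r_{\ell(t)-1}$. This is because $G_a$ lies outside the lock of a proper descendant of $t$, and \ref{L2} applies.
\end{enumerate}

\begin{lemma}
\label{lem:many}
The pair $(H,w_N)$ is an LP-type problem of dimension at most $5n/8$. The unique basis of $H$ consists of the key of the root in each block.
\end{lemma}
\begin{proof}
Call a pair $(w,A)$ \emph{consistent} if the following holds for all $F\subseteq G$. If $F$ and $G$ agree on every block in $A(F)$, then $w(F)=w(G)$ and $A(F)=A(G)$; otherwise, $w(F)<w(G)$. For a consistent pair, $V(F)$ is the set of elements outside $F$ in the blocks $A(F)$, and both LP-type axioms follow. We prove by induction on the level that $(u_t,I_t)$ and $(w_t,A_t)$ are consistent. Fix $F\subseteq G$.

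\paragraph{The pair $(u_t,I_t)$.}
For a leaf there is nothing to prove. If both sets open $\lambda$, or neither does, the claim is inherited from $\rho$ or $\lambda$, respectively. If only $G$ opens $\lambda$, then $u_t(F)<u_t(G)$. In this case $w_\lambda(F)\ne w_\lambda(G)$, so $F$ and $G$ differ on a block in $A_\lambda(F)=I_t(F)$, as required.

\paragraph{The pair $(w_t,A_t)$.}
If $F$ opens $t$, then so does $G$, and the claim holds. Assume that $F$ does not open $t$. If $F$ and $G$ differ on a block in $I_t(F)\subseteq A_t(F)$, then $u_t(F)<u_t(G)$, and hence $w_t(F)<w_t(G)$. So assume that they agree on $I_t(F)$. Then they have the same $u_t$ and $I_t$, and $F$ is in the hidden case if and only if $G$ is. If both are, the claim holds.

Otherwise $F$ is exposed with some block $a$, and $G_b\in\cK_t$ for all $b<a$. If $F_a=G_a$, then $G$ is exposed with the same block, value, and set $A_t$. If $F_a\ne G_a$, then $G$ opens $t$, or is exposed with a later block, or is exposed with block $a$ and $|G_a|>|F_a|$. In each of these cases $w_t(F)<w_t(G)$.

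\paragraph{The dimension.}
Let $c\defeq2Km+s$. We show by induction that every $G$ has a subset $F$ with $w_t(F)=w_t(G)$ and $|F|\le\ell(t)\,c$. If $G$ opens $t$, one key in each block suffices.

Otherwise, we first find $F'\subseteq G$ with $u_t(F')=u_t(G)$ and $|F'|\le(\ell(t)-1)c+Km$. For a leaf, take $F'=\emptyset$. If $G$ does not open $\lambda$, take the subset given by the induction for $\lambda$. If $G$ opens $\lambda$, take the subset for $\rho$ and add a key of $\lambda$ from each $G_a$.

By consistency, every set between $F'$ and $G$ has the same $u_t$ and $I_t$ as $G$, and agrees with $G$ on $I_t(G)$. In the hidden case we may therefore take $F=F'$. In the exposed case with block $a$, we add to $F'$ all of $G_a$ and a key of $t$ from each $G_b$ with $b<a$. This adds at most $s+Km$ elements and completes the induction.

The dimension is thus at most $kc=Ks/2+ks=5n/8$. The last claim holds because $w_N(G)=\top$ exactly when $G$ opens the root.
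\end{proof}

\subsection{Decodable locks}

We use the list-decoding algorithm for Reed--Solomon codes in the following form. The given points may share their first coordinates.

\begin{lemma}[\citealp{GS99}]
\label{lem:gs}
Given at most $M$ points of $\F_q^2$ and an integer $L\ge1$, one can list all polynomials over $\F_q$ of degree at most $L$ that pass through at least $2\sqrt{LM}$ of the points, in deterministic time polynomial in $M$, $L$, and $q$.
\end{lemma}

\begin{lemma}
\label{lem:decodable}
Let $k$ be a power of two and let $L\ge1$. There are an integer $m=\mathrm{poly}(k,L)$ and locks $\cK(v,\ell)$ of level $\ell$, for $v\in\{0,1\}^L$ and $\ell\in[k]$, such that the following tasks take time $\mathrm{poly}(k,L)$.
\begin{enumerate}[label=(\roman*)]
\item Given $v$, $\ell$, and $X$, decide whether $X\in\cK(v,\ell)$.
\item Given $\ell$ and $X$ with $|X|\le r_{\ell-1}$, list all $v$ with $X\in\cK(v,\ell)$.
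\end{enumerate}
\end{lemma}
\begin{proof}
Let $Q\defeq4k$, and let $q$ be the least power of $Q$ with $q\ge16LQ^5$. Let $\Tr:\F_q\to\F_Q$ be the trace. Set $m\defeq q^2$, so that $s=Qm$, and identify $[s]$ with $\F_q\times\F_q\times\F_Q$. Let $p_v$ be the polynomial of degree less than $L$ whose coefficients are the bits of $v$. For each $v$, the sets
\[
C_{v,z}\defeq\bigl\{\bigl(x,\ y,\ \Tr(y\,p_v(x))+z\bigr):x,y\in\F_q\bigr\},\qquad z\in\F_Q,
\]
partition $[s]$ into $Q$ classes of size $m$.

For $\ell<k$, let $X\in\cK(v,\ell)$ if $|X\cap C_{v,z}|\ge r_\ell/Q$ for some $z$. For $\ell=k$, use the same condition with $z=0$ only; it then says that $C_{v,0}\subseteq X$. Properties \ref{L1} and \ref{L3} are immediate, \ref{L2} follows by averaging over the classes, and (i) is clear.

For (ii), let $\delta(x)$ be the density of $X$ in $\{x\}\times\F_q\times\F_Q$. For $\sigma\in\F_q$ and $z\in\F_Q$, define
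\[
\eta(x,\sigma,z)\defeq\frac1q\bigl|\{y\in\F_q:(x,y,\Tr(y\sigma)+z)\in X\}\bigr|-\delta(x).
\]
Fix $x$ and draw $(\sigma,z)$ uniformly. The $q$ random variables $\Tr(y\sigma)+z$ are uniform and pairwise independent. Hence $\eta(x,\sigma,z)$ has mean $0$ and variance at most $1/(4q)$, which gives $\sum_{\sigma,z}\eta(x,\sigma,z)^2\le Q/4$.

Call $(x,\sigma)$ \emph{heavy} if $\eta(x,\sigma,z)\ge1/(2Q)$ for some $z$. By the last inequality there are at most $Q^3$ heavy pairs for each $x$, and so at most $M\defeq Q^3q$ in total. We find them by exhaustive search.

Suppose that $X\in\cK(v,\ell)$, as witnessed by $z$. Then
\[
\frac1q\sum_{x\in\F_q}\eta(x,p_v(x),z)=\frac{|X\cap C_{v,z}|}{m}-\frac{|X|}{s}\ge\frac{r_\ell-r_{\ell-1}}{s}=\frac1Q .
\]
Since $\eta\le1$, the pair $(x,p_v(x))$ is heavy for at least $q/(2Q)$ values of $x$. By the choice of $q$, we have $q/(2Q)\ge2\sqrt{LM}$. So Lemma~\ref{lem:gs}, applied to the heavy pairs, lists $p_v$. We filter the resulting list using (i).
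\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Main Theorem~\ref{thm:ueopl}]
Take an instance of \Line. By padding the potential, we may assume that $k$ is a power of two. For $0\le t\le N$, let $v_t$ be the last vertex of the line whose potential is at most $t$. Then $v_0=0^L$, and $v_N$ is the end of the line.

We can \emph{verify} whether $x=v_t$ in polynomial time. Indeed, this holds if and only if $x$ is on the line, $\Phi(x)\le t$, and either $P(S(x))\ne x$ or $\Phi(S(x))>t$. We can also compute $v_t$ from $v_{t-1}$, because $v_t\in\{v_{t-1},S(v_{t-1})\}$.

Apply Lemma~\ref{lem:many} to the locks $\cK_t\defeq\cK(v_t,\ell(t))$, and set $d\defeq5n/8$. We must evaluate $w_N(G)$ in polynomial time whenever $|G|\le d+1\le3n/4$. Fix a block $b$ with $|G_b|\le r_0$.

For a set $X$ with $|X|\le r_{\ell(t)-1}$, to \emph{decode $X$ at $t$} means to run Lemma~\ref{lem:decodable}(ii) and check whether any listed string is $v_t$. This produces $v_t$ if $X\in\cK_t$, and otherwise establishes that $X\notin\cK_t$. Once $v_t$ is known, we can test any set for membership in $\cK_t$.

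The following recursive procedure receives a node $t$ and the string $v_f$, where $f+1$ is the first node in the subtree of $t$. It returns $w_t(G)$ and $A_t(G)$. If $G$ opens $t$, it also returns $v_t$.
\begin{enumerate}
\item Decode $G_b$ at $t$. If this does not produce $v_t$, then $G$ does not open $t$. If it does, test all blocks. If $G$ opens $t$, return.
\item If $t$ is not a leaf, call the procedure on $(\lambda,v_f)$. If $G$ opens $\lambda$, also call it on $(\rho,v_\lambda)$. We now know $u_t(G)$ and $I_t(G)$.
\item If $I_t(G)=\emptyset$, then $v_{t-1}$ is known by \ref{F1}. For a leaf it is $v_f$, and otherwise it is $v_\rho$. Compute $v_t$ from it, and evaluate the exposed case.
\item If $I_t(G)\ne\emptyset$, choose $a\in I_t(G)$. By \ref{F2}, we can decode $G_a$ at $t$. If $G_a\notin\cK_t$, we are in the hidden case, whose value does not involve $v_t$. Otherwise we obtain $v_t$ and evaluate the definition directly.
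\end{enumerate}
Whenever step 2 makes two calls, the first one returns in step 1. Starting from $(N,v_0)$, there are therefore fewer than $2k$ calls, each of which takes polynomial time. This gives the circuit for $w_N$.

Finally, each block of the unique basis of $H$ is the key of $\cK_N$, which has $m\le r_{k-1}$ elements. Decoding it at $N$ yields $v_N$, the end of the line.
\end{proof}

The reduction uses only the ability to verify $v_t$ and to compute it from $v_{t-1}$. It therefore applies unchanged to the sink-of-verifiable-line problem, which gives the cryptographic consequence stated in Section~\ref{sec:results}.

\section{Conclusion}
\label{sec:conclusion}

We showed that LP-type problems require $2^{\Omega(d^{1/3})}$ queries, that the best pivot rule for them takes $2^{\widetilde\Theta(\sqrt d)}$ steps when there are polynomially many constraints, and that they are $\PUEOPL$-hard. Two questions remain. The first is whether the correct exponent for arbitrary algorithms is $1/3$, $1/2$, or something in between. The second is whether comparable lower bounds hold for unique sink orientations. Our construction relies on sets that contain many interchangeable keys, and we do not know how to remove this degeneracy.

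\begin{thebibliography}{99}
\small

\bibitem[Anagnostides et~al.(2026)]{APY26}
I.~Anagnostides, I.~Panageas, and J.~Yan.
The complexity of Nash equilibrium in network congestion and coordination games.
arXiv:2609.33225, 2026.

\bibitem[Babichenko and Rubinstein(2021)]{BR21}
Y.~Babichenko and A.~Rubinstein.
Settling the complexity of Nash equilibrium in congestion games.
In \emph{STOC}, 2021.

\bibitem[Batziou et~al.(2026)]{BFHS26}
E.~Batziou, J.~Fearnley, A.~Hollender, and R.~Savani.
No polynomial-time algorithm for Tarski fixed points unless cryptographic assumptions fail.
arXiv:2611.27977, 2026.

\bibitem[Bennett(1989)]{Bennett89}
C.~H. Bennett.
Time/space trade-offs for reversible computation.
\emph{SIAM Journal on Computing}, 18(4), 1989.

\bibitem[Bennett et~al.(1997)]{BBBV97}
C.~H. Bennett, E.~Bernstein, G.~Brassard, and U.~Vazirani.
Strengths and weaknesses of quantum computing.
\emph{SIAM Journal on Computing}, 26(5), 1997.

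\bibitem[Bitansky et~al.(2015)]{BPR15}
N.~Bitansky, O.~Paneth, and A.~Rosen.
On the cryptographic hardness of finding a Nash equilibrium.
In \emph{FOCS}, 2015.

\bibitem[Chen et~al.(2026)]{CGLRY26}
X.~Chen, R.~Gao, Y.~Li, A.~Rubinstein, and M.~Yannakakis.
Tarski fixed points in quasi-FPT queries.
arXiv:2610.07055, 2026.

\bibitem[Daskalakis and Papadimitriou(2011)]{DP11}
C.~Daskalakis and C.~Papadimitriou.
Continuous local search.
In \emph{SODA}, 2011.

\bibitem[Fan and Kim(2026)]{FK26}
C.~Fan and J.~Kim.
A polynomial-time algorithm for ARRIVAL.
arXiv:2611.33785, 2026.

\bibitem[Fearnley(2026)]{Fearnley26}
J.~Fearnley.
How OpenAI solved the $L_\infty$-norm contraction problem in polynomial time.
arXiv:2612.02217, 2026.

\bibitem[Fearnley et~al.(2020)]{FGMS20}
J.~Fearnley, S.~Gordon, R.~Mehta, and R.~Savani.
Unique end of potential line.
\emph{Journal of Computer and System Sciences}, 114, 2020.

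\bibitem[Fearnley et~al.(2022)]{FGHS22}
J.~Fearnley, P.~W. Goldberg, A.~Hollender, and R.~Savani.
The complexity of gradient descent: CLS = PPAD $\cap$ PLS.
\emph{Journal of the ACM}, 70(1), 2022.

\bibitem[Friedmann et~al.(2011)]{FHZ11}
O.~Friedmann, T.~D. Hansen, and U.~Zwick.
Subexponential lower bounds for randomized pivoting rules for the simplex algorithm.
In \emph{STOC}, 2011.

\bibitem[Garg et~al.(2021)]{GKNS21}
A.~Garg, R.~Kothari, P.~Netrapalli, and S.~Sherif.
No quantum speedup over gradient descent for non-smooth convex optimization.
In \emph{ITCS}, 2021.

\bibitem[G{\"a}rtner(1995)]{Gartner95}
B.~G{\"a}rtner.
A subexponential algorithm for abstract optimization problems.
\emph{SIAM Journal on Computing}, 24(5), 1995.

\bibitem[G{\"a}rtner et~al.(2008)]{GMRS08}
B.~G{\"a}rtner, J.~Matou{\v s}ek, L.~R{\"u}st, and P.~{\v S}kovro{\v n}.
Violator spaces: Structure and algorithms.
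\emph{Discrete Applied Mathematics}, 156(11), 2008.

\bibitem[Ghosh et~al.(2026)]{GGH26}
A.~Ghosh, P.~W. Goldberg, and A.~Hollender.
The complexity of computing a unique Nash equilibrium.
arXiv:2612.13114, 2026.

\bibitem[Guruswami and Sudan(1999)]{GS99}
V.~Guruswami and M.~Sudan.
Improved decoding of Reed--Solomon and algebraic-geometry codes.
\emph{IEEE Transactions on Information Theory}, 45(6), 1999.

\bibitem[Halman(2007)]{Halman07}
N.~Halman.
Simple stochastic games, parity games, mean payoff games and discounted payoff games are all LP-type problems.
\emph{Algorithmica}, 49(1), 2007.

\bibitem[Hansen and Zwick(2026)]{HZ26}
T.~D. Hansen and U.~Zwick.
An improved randomized algorithm for finding sinks of acyclic unique sink orientations of the binary hypercube.
arXiv:2610.22546, 2026.

\bibitem[Hub{\'a}{\v c}ek and Yogev(2020)]{HY20}
P.~Hub{\'a}{\v c}ek and E.~Yogev.
Hardness of continuous local search: Query complexity and cryptographic lower bounds.
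\emph{SIAM Journal on Computing}, 49(6), 2020.

\bibitem[Kalai(1992)]{Kalai92}
G.~Kalai.
A subexponential randomized simplex algorithm.
In \emph{STOC}, 1992.

\bibitem[Ludwig(1995)]{Ludwig95}
W.~Ludwig.
A subexponential randomized algorithm for the simple stochastic game problem.
\emph{Information and Computation}, 117(1), 1995.

\bibitem[Matou{\v s}ek(1994)]{Matousek94}
J.~Matou{\v s}ek.
Lower bounds for a subexponential optimization algorithm.
\emph{Random Structures \& Algorithms}, 5(4), 1994.

\bibitem[Matou{\v s}ek et~al.(1996)]{MSW96}
J.~Matou{\v s}ek, M.~Sharir, and E.~Welzl.
A subexponential bound for linear programming.
\emph{Algorithmica}, 16, 1996.

\bibitem[Matou{\v s}ek and {\v S}kovro{\v n}(2007)]{MSk07}
J.~Matou{\v s}ek and P.~{\v S}kovro{\v n}.
Removing degeneracy may require a large dimension increase.
\emph{Theory of Computing}, 3, 2007.

\bibitem[Matou{\v s}ek and Szab{\'o}(2006)]{MS06}
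J.~Matou{\v s}ek and T.~Szab{\'o}.
Random edge can be exponential on abstract cubes.
\emph{Advances in Mathematics}, 204(1), 2006.

\bibitem[Schurr and Szab{\'o}(2004)]{SS04}
I.~Schurr and T.~Szab{\'o}.
Finding the sink takes some time: An almost quadratic lower bound for finding the sink of unique sink oriented cubes.
\emph{Discrete \& Computational Geometry}, 31(4), 2004.

\bibitem[Sharir and Welzl(1992)]{SW92}
M.~Sharir and E.~Welzl.
A combinatorial bound for linear programming and related problems.
In \emph{STACS}, 1992.

\bibitem[Sudan et~al.(2001)]{STV01}
M.~Sudan, L.~Trevisan, and S.~Vadhan.
Pseudorandom generators without the XOR lemma.
\emph{Journal of Computer and System Sciences}, 62(2), 2001.

\bibitem[Szab{\'o} and Welzl(2001)]{SzW01}
T.~Szab{\'o} and E.~Welzl.
Unique sink orientations of cubes.
In \emph{FOCS}, 2001.

\end{thebibliography}
\end{document}
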